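\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfe}{\mathsf{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\title{Betti numbers of random real hypersurfaces\\ near the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

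\begin{document}
\maketitle

\begin{abstract}
We consider random real hypersurfaces of large degree in a smooth real projective manifold of dimension $n$. We determine, up to a power of $\log n$, the normalized leading coefficient of each expected Betti number, in all the degrees where this coefficient is at least a negative power of $n$. At distance $k$ from the middle dimension it is $n^{-1/2}e^{-\pi k}$ as long as $\pi k\le\log n$, and it has a Gaussian decay beyond this threshold. The proof counts the persistence bars of the Bargmann--Fock field according to their degree, length and level.
\end{abstract}

\section*{Introduction}

In which degrees does a random real hypersurface carry its homology? Podkorytov \cite{Po} and B\"urgisser \cite{Bu} computed the alternating sum of its expected Betti numbers in $\R P^n$. Gayet and Welschinger showed that each of these numbers has order $\sqrt d^{\,n}$, where $d$ is the degree and $n$ the ambient dimension. Their upper bound \cite{GW1} comes from Morse theory, while their lower bound \cite{GW2} has a coefficient which is doubly exponentially small in $n$. Nazarov and Sodin \cite{NS} obtained an asymptotic law for the number of components, and Wigman \cite{Wi} one for the Betti numbers of the small components, in both cases with unknown coefficients. For nonzero levels of a Gaussian field, Gayet \cite{Ga} showed that the Morse bound on the number of components becomes sharp as the level goes to infinity. Here we find the size of the individual coefficients, at the zero level, in large dimensions.

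We work in the setting of \cite{GW1}. Thus $X$ is a smooth real projective manifold of dimension $n$, and $(L,h)$ is a real Hermitian line bundle of positive curvature on $X$. The space $\R H^0(X,L^d)$ carries the Gaussian measure of the $L^2$-product given by $h$ and a volume form. We fix a field $\K$ and write $E(b_j)$ for the expectation of $\dim H_j(\R C_\sigma;\K)$, where $\R C_\sigma$ is the real zero locus of the random section $\sigma$. The main theorem of \cite{GW1} bounds $\limsup d^{-n/2}E(b_j)$ by an expected determinant of symmetric matrices of index $j$. In the normalization (\ref{def-a}) below, these bounds have a sum which tends to $2\sqrt2/\pi$ as $n\to\infty$.

\begin{Theorem}\label{main}
There are numbers $a_{j,n}$, depending only on $j$, $n$ and $\K$, such that
\begin{equation}\label{def-a}
\lim_{d\to\infty}\frac{E(b_j)}{\sqrt d^{\,n}}=a_{j,n}\,\frac{\Vol_h(\R X)}{\Vol_{FS}(\R P^n)}.
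\end{equation}
For every $A\ge1$ there are $C$ and $n_0$, independent of $\K$, with the following property. Let $n\ge n_0$ and $x=\pi\left|j-\frac{n-1}2\right|\le A\log n$. Then
$$(\log n)^{-C}\,\bar a_{j,n}\le a_{j,n}\le(\log n)^{C}\,\bar a_{j,n},\qquad
\bar a_{j,n}=\begin{cases}\dfrac{1}{\sqrt n}\,e^{-x}&\text{if }x\le\log n,\\[3mm]
\dfrac1n\,\exp\Big(-\dfrac{x^2}{2\log n}\Big)&\text{if }x\ge\log n.\end{cases}$$
The sum of all the other $a_{j,n}$ is at most $(\log n)^Cn^{-1-A^2/2}$.
\end{Theorem}

The existence of the limit is a gluing argument which completes the local results of \cite{Wi} and \cite{St}. The substance of the theorem is the two-sided estimate. It holds for each single degree and for both parities of $n$, although the Euler characteristic vanishes when $n$ is even.

\begin{Corollary}\label{cor}
If $|j-n/2|/\log n\to c\in[0,\infty)$, then $-\log a_{j,n}/\log n$ converges to $\frac12+\pi c$ when $c\le1/\pi$, and to $1+\frac12\pi^2c^2$ when $c\ge1/\pi$. Moreover $\sum_ja_{j,n}=n^{-1/2}(\log n)^{O(1)}$, and all but a proportion $o(1)$ of this sum comes from $O(\log\log n)$ degrees. \qed
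\end{Corollary}

So the bound of \cite{GW1} on the total Betti number is too large by a factor $n^{1/2+o(1)}$. We do not know whether the logarithmic factors in Theorem \ref{main} can be removed. Note also that \cite{GW1} bounds the least number of critical points of index $j$ of a Morse function on $\R C_\sigma$. Our lower bound applies to this number as well, but our upper bound is only proved for Betti numbers.

The two regimes are explained by the barcode of the local model, which is the Gaussian field $f$ on $\R^n$ with covariance $e^{-|x-y|^2/2}$. Densities per unit volume are defined in \S\ref{notations}.

\begin{Theorem}\label{bars}
Let $n$ and $j$ be as in Theorem \ref{main} and $(\log n)^C/n\le\de\le(\log n)^{-C}$. Up to a factor between $(\log n)^{-C}$ and $(\log n)^C$, the density of the bars of $f$ of degree $j$ which are longer than $\de/\sqrt n$ equals $(n/2\pi e)^{n/2}/\sqrt{n\de}$.
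\end{Theorem}

Roughly speaking, the proof shows that the values of $\sqrt nf$ at which the bars with $\de=e^{-t}$ occur are Gaussian, with mean $\pi(j-n/2)$ and variance $t$. These bars therefore contribute $n^{-1/2}\exp(-t/2-x^2/2t)$ to $a_{j,n}$. The best choice is $t=x$, until $t$ reaches its largest value $\log n$.

For the upper bounds, we add to $f$ a small function of its Hessian which removes most of the fluctuations of the Morse index, and with them most of the critical points. We then count the surgeries needed to come back to $f$. This function is built from the Lagrangian angle of Harvey and Lawson \cite{HL}. For the lower bounds, we note that being an endpoint of a short bar is a monotone property of the field, and that the heat flow acts on $f$ as a dilation. Together these facts force the levels of the bars to be spread out. This is compatible with the oscillations of the mean Euler characteristic only if bars are numerous in every degree. These oscillations were observed by Auffinger and Ben Arous \cite{AB} for spin glasses. Barcodes of Gaussian fields and their Euler characteristic were studied in \cite{ABBSW,BB}, and the description of topological variations by critical points is used systematically in \cite{BMR}.

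Section \ref{part1} proves the theorems, assuming two estimates on random symmetric matrices. These are established in Section \ref{part2}.

\tableofcontents

\section{Expected Betti numbers and barcodes}\label{part1}

\subsection{Notations}\label{notations}

We fix $A\ge1$ and take $n$ large. The letters $C,c$ denote positive constants which depend only on $A$. We set
$$\ell=\log n,\qquad m=\ell^{C_0},\qquad \omega=\Big(\frac n{2\pi e}\Big)^{n/2},\qquad\alpha=\frac{\omega}{\sqrt n},\qquad s_j=\pi\Big(j-\frac n2\Big),$$
where $C_0\ge10$ is a constant chosen in \S\ref{keyproof}. We write $a\lesssim b$ for $a\le\ell^Cb$, and $a\asymp b$ for $cb\le a\le Cb$. A quantity is \emph{negligible} if it is $O(\omega e^{-\ell^2})$. The parameter $\la$ is always real, with $|\la|\le A+1$.

\paragraph{The field.} Expand $e^{|y|^2/2}f(x+y)=\sum_k\frac1{k!}T^{(k)}(x)(y,\dots,y)$. For fixed $x$ the symmetric tensors $T^{(k)}$ are independent. Each one is distributed as $k!^{-1/2}$ times the sum of the $k!$ transposes of a tensor with independent standard Gaussian entries. We write $p,G,T,Q$ for $T^{(1)},\dots,T^{(4)}$. So $p=\nabla f$, and $G=\nabla^2f+f\,\mathrm{Id}$ is a GOE matrix, with density proportional to $e^{-\tr G^2/4}$. Differentiating the expansion gives
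\begin{equation}\label{wick}
\partial_aT^{(k)}_{c_1\dots c_k}=T^{(k+1)}_{ac_1\dots c_k}-\sum_l\de_{ac_l}T^{(k-1)}_{c_1\dots\widehat{c_l}\dots c_k}.
\end{equation}

The \emph{level} of a point $x$ is $s(x)=\sqrt nf(x)$. Let $\cC=[0,r]^n$ and $\cC^s=\{x\in\cC:s(x)\le s\}$. Almost surely, $f$ is a stratified Morse function on $\cC$ with distinct critical values \cite{GM}. The family $H_*(\cC^s;\K)$ then splits into intervals, the \emph{bars}, whose lengths we measure in the variable $s$. An interior critical point of index $j$ is either the birth of one bar of degree $j$ or the death of one bar of degree $j-1$.

The \emph{density} of a quantity $\Phi$ attached to $f_{|\cC}$ is
$$\langle\Phi\rangle=\int_{r_0}^{er_0}r^{-n}\,\E\Phi\ \frac{dr}r.$$
By the Kac--Rice formula \cite[Chapter 6]{AW}, the critical points lying on $\partial\cC$ or within distance one of it contribute $O_n(1/r)$ to each of the quantities $r^{-n}\E\Phi$ below. We take $r_0$ so large, depending on $n$, that these contributions are negligible, and we omit them.

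\paragraph{Matrices.} Let $\mu_n$ be the semicircle measure of mass $n$, with density $\frac1{2\pi}\sqrt{4n-t^2}$. For a symmetric matrix $B$ with eigenvalues $\beta_a$ and for $\im z>0$, we set
$$\cL_B(z)=\sum_a\log(\beta_a-z)+\frac{i\pi n}2,\qquad U(z)=\int\log(t-z)\,d\mu_n+\frac{i\pi n}2,\qquad M=-U'.$$
Thus $\im\cL_B(i\eta)=\sum\arctan(\beta_a/\eta)$, which tends to $-s_{\ind B}$ as $\eta\to0$. Classically $M^2+zM+n=0$, $|M|\le\sqrt n$, $e^{U(0)}=(2\pi)^{n/2}\omega$ and
\begin{equation}\label{U}
U(z)=U(0)-i\sqrt n\,z+O(|z|^2),\qquad\re U(u)\le U(0)+u^2/4\quad(u\in\R).
\end{equation}
Let $N_G(t)$ be the number of eigenvalues of $G$ in $(-\infty,t]$, and
$$\La=1+\|G\|/\sqrt n+\sup_t\big|N_G(t)-\mu_n(-\infty,t]\big|.$$
An integration by parts gives
\begin{equation}\label{disc}
\Big|\tr g(G)-\int g\,d\mu_n\Big|\le\min(\La,n)\int|g'|,\qquad|\cL_G(z)-U(z)|\le C\La\ell\quad(\im z\ge1/n),
\end{equation}
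where $|g'|$ need only be integrated over $|t|\le2\La\sqrt n$. We prove in Lemma \ref{tail} that
\begin{equation}\label{gauss}
\Pro(\La>t)\le e^{-ct^2/\ell}\qquad\text{for }t\ge C\ell.
\end{equation}

\paragraph{Critical points.} The density of the critical points with value $u=s/\sqrt n$ and Hessian $H=G-u$ is the measure
$$d\nu=(2\pi)^{-(n+1)/2}e^{-u^2/2}\,|\det H|\,du\,d\Pro(G).$$
We call such a point \emph{regular} if $\La\le\ell^3$.

\begin{Lemma}\label{negl}
The mass of $\nu$ is at most $\omega e^{C\ell^3}$, and the mass of the irregular points is negligible. Let $|s_*|\le m$, and consider the points whose level $s$ and index $k$ are such that $s_*$ lies between $s$ and $s_k$, endpoints included. For these points, both assertions remain true with the weight $e^{C|s-s_*|}(n+\La+|s|)^C$, and the regular ones satisfy $|s-s_k|\le C\ell^3$.
\end{Lemma}

\begin{proof}
By (\ref{U}) and (\ref{disc}), $d\nu\le\omega e^{C\La\ell-u^2/4}\,du\,d\Pro$, so the first sentence follows from (\ref{gauss}). The function $\Xi(s)=\pi(\mu_n(-\infty,s/\sqrt n]-n/2)$ is nondecreasing, has slope at least $1/2$ on $[-n,n]$, and equals $s+O(1)$ on $[-2m,2m]$. Since $k=N_G(u)$, we have $|s_k-\Xi(s)|\le\pi\La$. Hence $\min(|s-s_*|,n)\le C\La$. This gives the last assertion. It also gives $C|s-s_*|\le C'\La+u^2/8$, so the weight is harmless.
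\end{proof}

\subsection{Statement of the results}

Set $I(x)=\inf_{0<t\le\ell}\frac12(t+x^2/t)$. This equals $|x|$ if $|x|\le\ell$ and $\frac12(\ell+x^2/\ell)$ otherwise.

\begin{Theorem}\label{euclid}
If $|s_j|\le A\ell+2$, then $\alpha e^{-I(s_j)}\lesssim\langle b_j(\cC^0)\rangle\lesssim\alpha e^{-I(s_j)}$. The sum of $\langle b_j(\cC^0)\rangle$ over the other degrees is $\lesssim\alpha n^{-(1+A^2)/2}$.
\end{Theorem}

The proof uses the following deformation of $f$. Let $f'$ be an independent copy of $f$. For $m\le K\le n/m$, put $\ep=m/n$, $\eta_0=m/\sqrt n$, $\eta_1=\sqrt n/K$ and
\begin{equation}\label{FK}
F_K=f+\Psi(G)+\sqrt\ep f',\qquad\Psi(G)=\frac1{2n}\int_{\eta_0}^{\eta_1}\theta(\eta)\,d\eta,\qquad\theta(\eta)=\im\cL_G(i\eta).
\end{equation}
For $K=n/m$ the correction vanishes, and $F_K$ is distributed as $\sqrt{1+\ep}\,f$. The next estimate is proved in \S\ref{keyproof}. Its left-hand side is a weighted Kac--Rice density.

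\begin{Proposition}\label{key}
For $m\le K\le n/m$ and $|s|\le m$,
$$\E\Big[\de_0\big(F_K-s/\sqrt n\big)\,\de_0(\nabla F_K)\,\La\,|\det\nabla^2F_K|\,e^{\la(s-s_{\ind\nabla^2F_K})}\Big]\lesssim\omega K^{(1+\la^2)/2}.$$
\end{Proposition}

\subsection{Reduction to the Bargmann--Fock field}

\begin{Proposition}\label{reduction}
The limit $\beta_j=\lim_{r\to\infty}r^{-n}\E\,b_j(\cC^0)$ exists, and $d^{-n/2}E(b_j)$ converges to $2\pi^{n/2}\beta_j\Vol_h(\R X)$.
\end{Proposition}

\begin{proof}
Here $n$ and $X$ are fixed. On $\R X$, write $\sigma$ locally as a function $f_d$ times a real unit section. The covariance of $f_d$ is half the Bergman kernel. Take normal coordinates dilated by $\sqrt{\pi d}$, and normalize the variance at the centre. By the near-diagonal expansion of the Bergman kernel \cite[Chapter 4]{MM}, this covariance converges to $e^{-|x-y|^2/2}$ in $C^\infty$ on compact sets, uniformly in the centre.

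Fix $r\ge1$. Cover all but $o(1)$ of the volume of $\R X$ by disjoint cubes of side $r$ in such coordinates. Let $\Omega$ be their union, $\Omega'$ the closure of its complement, and $Z=\R C_\sigma$. The Mayer--Vietoris sequence gives
$$|b_j(Z)-b_j(Z\cap\Omega)|\le b_*(Z\cap\Omega')+b_*(Z\cap\partial\Omega).$$
Apply stratified Morse theory to $|f_d|$. The right-hand side is at most $b_*(\Omega')+b_*(\partial\Omega)=O(1+d^{n/2}r^{-n})$, plus a constant times the number of critical points of $f_d$ on the strata of $\Omega'$. By the Kac--Rice formula, its expectation is $O(d^{n/2}/r)+o(d^{n/2})$.

On each cube, the $j$-th Betti number of the zero set converges in law to $b_j(f^{-1}(0)\cap\cC)$, because this number is almost surely locally constant at $f$. It is dominated by a constant times the number of stratified critical points, which converges in law and, by Kac--Rice, in mean. So the expectations converge as well. Since $\cC$ is contractible and $f$ is symmetric, Mayer--Vietoris gives $\E\,b_j(f^{-1}(0)\cap\cC)=2\E\,b_j(\cC^0)+O(1)$.

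Hence the upper and lower limits of $(\pi d)^{-n/2}E(b_j)$ both equal $2r^{-n}\E\,b_j(\cC^0)\Vol_h(\R X)+O(1/r)$. It remains to let $r\to\infty$.
\end{proof}

\subsection{Upper bounds}

\begin{Proposition}\label{upper}
For $m/n\le\de\le1/m$, $|s|\le m/2$ and $r\ge r_0$,
$$\sum_je^{\la(s-s_j)}\,r^{-n}\,\E\,b_j(\cC^{s+\de},\cC^s)\lesssim\alpha\big(\de^{(1-\la^2)/2}+n^{(\la^2-1)/2}\big).$$
\end{Proposition}

\begin{proof}
We may replace $f$ by $F_{n/m}$, after multiplying both levels by $\sqrt{1+\ep}$. Let $K$ decrease from $n/m$ to $1/\de$. The pair of sublevel sets changes only when a critical value crosses one of the two levels. These crossings are the zeros of $(\log K,x)\mapsto(F_K-u,\nabla F_K)$, for two values of $u$. Given $f$, this map is a smooth Gaussian field which is nondegenerate at each point. So its zeros are almost surely nondegenerate and are counted by the Kac--Rice formula.

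A crossing of index $k$ adds or removes one $k$-cell in one of the two sets. It changes one relative Betti number by one, in a degree at distance at most one from $k$. The Jacobian at a zero is $|\det\nabla^2F_K|$ times
$$\Big|\frac{\partial F_K}{\partial\log K}\Big|=\frac{\eta_1|\theta(\eta_1)|}{2n}\le\frac{C\La}{K\sqrt n}.$$
By Proposition \ref{key}, the weighted density of crossings is thus $\lesssim\alpha\int_{1/\de}^{n/m}K^{(\la^2-1)/2}\,dK/K$.

When $K=1/\de$, the relative Betti numbers are at most the numbers of critical points between the two levels. By Proposition \ref{key} again, their weighted density is $\lesssim(\de/\sqrt n)\,\omega\,\de^{-(1+\la^2)/2}$.
\end{proof}

We say that $(\de,\la)$ is \emph{admissible} if $m/n\le\de\le1/m$ and if either $|\la|\le1$ or $\de\lesssim1/n$. In the second case, the exponents in our estimates depend on the one implicit in $\de\lesssim1/n$. We put
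$$N=N(\de,\la)=\alpha\,\de^{-(1+\la^2)/2},\qquad e_\la(s)=e^{\la(s-s_j)}.$$

\begin{Corollary}\label{length}
Let $(\de,\la)$ be admissible, $|s_j|\le m/3$ and $r\ge r_0$. Let $l(x)$ be the length of the bar which has the critical point $x$ as an endpoint. Then
$$r^{-n}\,\E\sum_{\ind x=j}\min(l(x),\de)\,e_\la(s(x))\lesssim\de N.$$
\end{Corollary}

\begin{proof}
The number $b_j(\cC^{s+\de},\cC^s)$ counts the points of index $j$ with level in $(s,s+\de]$ whose bar does not have its other endpoint in this interval. A given $x$ is counted for a set of $s$ of measure $\min(l(x),\de)$. Integrate Proposition \ref{upper} over $|s|\le m/2$. The points with $|s(x)|\ge m/2-1$ are negligible by Lemma \ref{negl}.
\end{proof}

\subsection{Short bars and the heat flow}

For a critical point $x$, let $\sfb^\de(x)=1$ if $x$ is the birth of a bar of length at most $\de$, and $\sfb^\de(x)=0$ otherwise. Define $\sfd^\de(x)$ in the same way for deaths.

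Put $g=f-f(x)$ and $\Omega=\{g<0\}\cap\cC$. If $x$ has index $j$, then $H_j(\Omega\cup\{x\},\Omega)\simeq\K$ is generated by a small disc in any maximal negative subspace of the Hessian. The decomposition into bars shows that:
\begin{itemize}
\item $\sfb^\de(x)=1$ if and only if this generator lifts to a class of $H_j(\Omega\cup\{x\})$ which vanishes in $\{\sqrt ng\le\de\}$;
\item $\sfd^\de(x)=0$ if and only if it lifts to $H_j(\Omega\cup\{x\},\{\sqrt ng<-\de\})$.
\end{itemize}
We take these conditions as definitions for any smooth function $g$ on $\cC$ with a nondegenerate critical point of value $0$ at $x$. They are invariant under diffeomorphisms fixing $x$. Suppose that $\tilde g\le g$ are two such functions with the same index. The inclusions of sublevel sets then send generator to generator. Therefore
\begin{equation}\label{mono}
\sfb^\de\text{ and }1-\sfd^\de\text{ can only increase when $g$ is replaced by }\tilde g\le g.
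\end{equation}

Condition $f$ to have a critical point at $x$ with value $u$ and Hessian $H$. Then
\begin{equation}\label{palm}
g(x+y)=e^{-|y|^2/2}\Big(\frac12\langle Hy,y\rangle+\sum_{k\ge3}\frac{T^{(k)}(y,\dots,y)}{k!}\Big)-u\,\rho(y),
\end{equation}
where $\rho(y)=1-e^{-|y|^2/2}(1+|y|^2/2)\ge e^{-|y|^2/2}|y|^4/8$. For an indicator $\sfe$, let $\bar\sfe(H,u)$ be its average over the tensors $T^{(k)}$, $k\ge3$, over $x\in\cC$ and over $r$. The Kac--Rice formula reads
$$\Big\langle\sum_{\ind x=j}\sfe(x)\,\phi(H,u)\Big\rangle=\int\bar\sfe\,\phi\,d\nu_j,$$
where $\nu_j$ is the restriction of $\nu$ to the index $j$.

We use $(H,s)$ as coordinates, and write $\Div$ for the divergence with respect to $\nu$. Besides $\partial_s$, we consider for $\eta>0$ the vector field $W_\eta$ given by
$$\dot H=\frac1{\sqrt n}\,\frac{H^2}{H^2+\eta^2},\qquad\dot s=-1.$$
The flow of any linear combination of these two fields preserves the index and the ordered eigenbasis of $H$. The next proposition says that $\bar\sfe$ is almost invariant under $W_\eta$.

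\begin{Proposition}\label{influence}
Let $(\de,\la)$ be admissible, $|s_j|\le m/4$, $\eta\ge\ell^4/\sqrt n$ and $\sfe\in\{\sfb^\de,1-\sfd^\de\}$. Let $\phi$ be a $C^1$ function with $|\phi|\le e_\la$ and $|W_\eta\phi|\le(n+\La+|s|)^Ce_\la$. Then
$$\Big|\int\bar\sfe\,\Div(\phi W_\eta)\,d\nu_j\Big|\lesssim K\de N,\qquad\text{where }K=1+\sqrt n/\eta.$$
\end{Proposition}

\begin{proof}
\emph{Step 1: the field $\partial_s$.} By (\ref{mono}) and (\ref{palm}), $\bar\sfe$ is nondecreasing in $s$. So $J_{\sfe,j}(\phi)=-\int\bar\sfe\,\Div(\phi\,\partial_s)\,d\nu_j$ is a positive linear form. We claim that
\begin{equation}\label{J}
J_{\sfe,j}(e_\la)\lesssim\de N.
\end{equation}
Put $\tau=\tr G/(2\sqrt n)$, so that $-\Div(e_\la\partial_s)=e_\la(\tau+s/n-\la)$. Then $J_{\sfb^\de,j}(e_\la)+J_{1-\sfd^\de,j+1}(e_\la)$ is the density of the sum, over the bars of degree $j$ and length at most $\de$, of
$$\big[e_\la(\tau+s/n-\la)\big](\text{birth})-\big[e_\la(\tau+s/n-\la)\big](\text{death}).$$
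By positivity it suffices to bound this density, for the degrees $j$ and $j-1$. The terms in $s/n-\la$ are $\lesssim\de N$ in absolute value, by Corollary \ref{length} and Lemma \ref{negl}.

For the terms in $\tau$, consider $f_t=(1+4t)^{n/4}e^{t\Delta}f$. Its spectral measure shows that it is distributed as $f(\cdot/\sqrt{1+4t})$. Its derivative at $t=0$ is $\Delta f+nf=\tr G$, so critical levels move at speed $2n\tau$. Give a bar $[\beta,\beta')$ of degree $j$ the weight $w=\int_\beta^{\min(\beta',\beta+\de)}e_\la$, and let $S(r)=\E\sum w$.

The field $f_t(x)$ is analytic in $(t,x)$. Its stratified critical values therefore follow finitely many subanalytic arcs, and the number of bars stays bounded. The barcode is continuous in $t$ by the stability theorem \cite{CEH}. Hence $\sum w$ is absolutely continuous in $t$, and its derivative is integrable by Kac--Rice. Since its expectation at time $t$ is $S(r/\sqrt{1+4t})$, the function $S$ is absolutely continuous, and $\E\sum\dot w=-2rS'(r)$ for almost every $r$. Integrating by parts and using Corollary \ref{length}, we get
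$$\Big|\Big\langle\sum\dot w\Big\rangle\Big|\le Cn\sup_{r\ge r_0}r^{-n}S(r)\lesssim n\de N.$$
For a short bar, $\dot w/2n=[e_\la\tau](\text{death})-[e_\la\tau](\text{birth})$. For a bar longer than $\de$, $\dot w/2n=\la w\,\tau(\text{birth})$. As $|\tau|\le C\La^2$, the long bars contribute $\lesssim\de N$ to $|\langle\sum\dot w\rangle|/2n$. This proves (\ref{J}).

\emph{Step 2: a good event.} For $t\ge\ell^4/\sqrt n$, let $\tilde D_t$ be diagonal in the ordered eigenbasis of $H$, with entries $(t+|a-j|/\sqrt n)^{-1/2}$. Let $\mathcal E$ be the event that $x$ is at distance more than one from $\partial\cC$ and that, as multilinear forms,
$$\|T^{(k)}\|\le Ck\sqrt{k!\,n}\quad(k\ge3),\qquad\|T(\tilde D_t\,\cdot,\tilde D_t\,\cdot,\tilde D_t\,\cdot)\|\le C\ell\,n^{1/4}/t\quad(t\ge\ell^4/\sqrt n).$$
By the Sudakov--Fernique inequality \cite{LT}, the last norm has mean at most $C\|\tilde D_t\|^2\|\tilde D_t\|_{HS}\le C\sqrt\ell\,n^{1/4}/t$. Its Lipschitz constant is at most $Ct^{-3/2}\le C\ell^{-2}n^{1/4}/t$. It is enough to consider dyadic values $t\le\sqrt n$. By Gaussian concentration, and the same argument for $T^{(k)}$, these inequalities fail with probability $O(e^{-c\ell^4})$. By Lemma \ref{negl}, we may thus replace $\sfe$ by $\sfe1_{\mathcal E}$ in the statement and in (\ref{J}). The event $\mathcal E$ is invariant under our flows, so $J_{\sfe,j}$ remains positive.

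\emph{Step 3: nearby critical points.} Assume that $\mathcal E$ holds and $\La\le3\ell^3$. We claim that
\begin{equation}\label{local}
\Big\langle\frac{H^2}{H^2+\eta^2}\,y,y\Big\rangle\lesssim K|y|^4
\end{equation}
whenever $|y|\ge1/2$ or $x+y$ is a critical point. The left-hand side is at most $|y|^2$. So we may assume that $x+y$ is critical and that $0<K|y|^2\le\ell^{-C'}$, with $C'$ as large as we wish.

By (\ref{palm}), $|Hy+\frac12T(y,y,\cdot)|\lesssim\sqrt n|y|^3$. Put $D_t=(H^2+t^2)^{-1/4}$. An interval of length $t$ contains at most $t\sqrt n+2\La$ eigenvalues, so $D_t\le C\tilde D_t$. Moreover $|D_t^{-1}y|^2\le|D_tHy|^2+t|y|^2$. Hence, for $t\ge\eta$,
$$|D_tHy|\lesssim\frac{n^{1/4}}t\big(|D_tHy|^2+t|y|^2\big)+\sqrt{\frac nt}\,|y|^3\lesssim\frac{n^{1/4}}t|D_tHy|^2+n^{1/4}|y|^2.$$
If $|D_tHy|^2=t|y|^2$ for some $t\ge\eta$, we obtain $\eta\lesssim\sqrt n|y|^2$, which we have excluded. Since $|D_tHy|^2<t|y|^2$ for large $t$, this inequality also holds at $t=\eta$. Thus $|D_\eta Hy|\lesssim n^{1/4}|y|^2$. The left-hand side of (\ref{local}) is at most $|D_\eta Hy|^2/\eta$, and the claim follows.

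\emph{Step 4: comparison of $W_\eta$ with $\partial_s$.} Let $\varkappa=\ell^CK$ with $C$ large. Move $(H,s)$ along $\varkappa\partial_s\pm W_\eta$, staying in $\{\La\le3\ell^3\}$, and let $g_t$ be the resulting functions (\ref{palm}). By (\ref{local}), $\dot g_t<0$ where $|y|\ge1/2$ and at all the critical points other than $x$. Near $x$, we have $\dot g_t=O(|y|^2)=O(|\nabla g_t|^2)$. By compactness, $\dot g_t\le\chi|\nabla g_t|^2$ for some smooth $\chi\ge0$ supported in $\{|y|\le1\}$. The flow $\varphi_t$ of $-\chi\nabla g_t$ fixes $x$ and satisfies $g_t\circ\varphi_t\le g_0$. By (\ref{mono}), $\bar\sfe$ is nondecreasing along both fields $\varkappa\partial_s\pm W_\eta$.

It follows that $|\int\bar\sfe\Div(\psi W_\eta)\,d\nu_j|\le\varkappa J_{\sfe,j}(\psi)$ for every Lipschitz $\psi\ge0$ supported in $\{\La\le2\ell^3\}$. Apply this to the positive and negative parts of $\phi$, multiplied by a cutoff function of $\La$ which equals one on the regular points. Since $\La$ is $C\sqrt n$-Lipschitz, the cutoff produces a negligible error. We conclude by (\ref{J}).
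\end{proof}

\subsection{The levels of the bars}

Let $\Pi_j^\de$ be the measure on the line of levels which gives the density of the points of index $j$ with $l(x)>\de$. For $\de'<\de$, let $\Sigma_j^{\de',\de}$ be the analogous measure for the births of the bars of degree $j$ with length in $(\de',\de]$. The corresponding indicators are $(1-\sfd^\de)-\sfb^\de$ and $\sfb^\de-\sfb^{\de'}$.

In this subsection $|s_j|\le m/4$, the pairs $(\de,\la)$ and $(\de',\la)$ are admissible, $\de\lesssim\de'$, and $\Sigma$ is either of these two measures. We set $\widehat\Sigma(\zeta)=\int e^{\zeta(s-s_j)}d\Sigma$. By Corollary \ref{length}, $\widehat\Sigma(\la)\lesssim N$. For a function $\Phi$, we denote by $\Phi_v$ its convolution with the centred Gaussian law of variance $v$.

\begin{Proposition}\label{smooth}
For $0\le v\le\log(1/\de)$, there is a positive measure $\Sigma'$ of mass $\widehat\Sigma(\la)$ such that, for every $\Phi\in C^2_b(\R)$,
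$$\Big|\int\Phi\,e_\la\,d\Sigma-\int\Phi_v\,d\Sigma'\Big|\lesssim\de N\int_0^ve^t\Big(\|\Phi_t'\|_\infty+(t+n^{-2})\|\Phi_t''\|_\infty\Big)dt.$$
In particular, for $|\xi|\le5/4$,
\begin{equation}\label{fourier}
|\widehat\Sigma(\la+i\xi)|\le e^{-v\xi^2/2}\big(\widehat\Sigma(\la)+\ell^Ce^v\de N\big).
\end{equation}
\end{Proposition}

\begin{proof}
For $0<q<1$, let $\eta=\sqrt n(1/q-q)$. Then $M(i\eta)=iq\sqrt n$ and $K=1+\sqrt n/\eta\asymp1/(1-q)$. Put $R=(H-i\eta)^{-1}$, $\tr R=Y_1+iY_2$ and
$$\Theta_q=(1-q)s-\im\cL_H(i\eta),$$
so that $\Theta_q\to s$ as $q\to0$. We have $H^2/(H^2+\eta^2)=1-\eta\im R$, and the Lebesgue divergence of the vector field $R$ is $-\frac12((\tr R)^2+\tr R^2)$. Direct differentiation then gives
\begin{align*}
\partial_q\Theta_q&=-s-\sqrt n(1+q^{-2})Y_1,\\
\sqrt n\,\Div W_\eta&=\eta Y_1\big(Y_2+\tfrac\eta2\big)+\tfrac12\eta uY_2+u+Y_1+\tfrac\eta2\im\tr R^2,\\
W_\eta\Theta_q&=-(1-q)-\partial_\eta(\eta Y_2)/(2\sqrt n).
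\end{align*}
The first inequality of (\ref{disc}) holds for $H$ with $\La'=\La+|s|$ in place of $\La$. So the four quantities $Y_1$, $Y_2-q\sqrt n$, $\eta\im\tr R^2$ and $\partial_\eta(\eta Y_2)-2\sqrt nq^3/(1+q^2)$ are $O(\La'/\eta)$. With $c_q=2/(1-q^2)$ and $a_q=1-q/(1+q^2)$, we obtain
\begin{equation}\label{stein}
\partial_q\Theta_q=-c_q\Div W_\eta+O(\La'^2K^2/n),\qquad W_\eta\Theta_q=-a_q+O(\La'qK/n).
\end{equation}

Let $t(q)=\int_0^q2a_qc_q\,dq$ and $w(q)=\int_0^qc_q\,dq$. Since $a_q=\frac12+\frac{(1-q)^2}{2(1+q^2)}$, we have $e^{t}\asymp K\asymp dt/dq$ and $t\ge q$. Let $\sfe$ be the indicator which defines $\Sigma$, and set
$$\mathcal J(q)=\int\bar\sfe\,e_\la\,\Phi_{t(q)}\big(\Theta_q+\la w(q)\big)\,d\nu_j.$$
Then $\mathcal J(0)=\int\Phi\,e_\la\,d\Sigma$. When $t(q)=v$, we have $\mathcal J(q)=\int\Phi_v\,d\Sigma'$, where $\Sigma'$ is the image of $\bar\sfe\,e_\la\nu_j$ under $\Theta_q+\la w(q)$. Along the way $K\le Cn/m$, so $\eta\ge\ell^4/\sqrt n$.

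By (\ref{stein}) and $W_\eta e_\la=-\la e_\la$,
\begin{align*}
\mathcal J'(q)&=\int\bar\sfe\,e_\la\big(\Phi_t'\,\partial_q\Theta_q+c_q\la\Phi_t'+c_qa_q\Phi_t''\big)d\nu_j\\
&=-c_q\int\bar\sfe\,\Div(e_\la\Phi_t'W_\eta)\,d\nu_j+O\Big(\ell^C\frac{K^2}nN\big(\|\Phi_t'\|_\infty+q\|\Phi_t''\|_\infty\big)\Big).
\end{align*}
For the error term we used $\widehat\Sigma(\la)\lesssim N$ and Lemma \ref{negl}. Proposition \ref{influence} bounds the first term by $\ell^CK^2\de N(\|\Phi_t'\|_\infty+n^{-2}\|\Phi_t''\|_\infty)$. As $1/n\le\de$, an integration in $q$ gives the first assertion. For (\ref{fourier}), take $\Phi=e^{i\xi s}$ and note that $\xi^2/2\le25/32<1$.
\end{proof}

\subsection{Lower bounds}

\begin{Proposition}\label{lower}
There are constants $C_1,C_2$ with the following property. Let $|s_j|\le A\ell+2$, $\de\le\ell^{-C_2}$ and $\de'=\de\ell^{-C_1}\ge m/n$. Then $\Sigma=\Sigma_j^{\de',\de}$ satisfies $\widehat\Sigma(\la)\gtrsim N(\de,\la)$ whenever $(\de,\la)$ is admissible.
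\end{Proposition}

\begin{proof}
\emph{Step 1: the Euler characteristic.} The function $\E\det(u-G)$ is the monic Hermite polynomial $\mathrm{He}_n(u)$. The function $y=e^{-u^2/4}\mathrm{He}_n$ has the parity of $n$ and solves $y''+(n+\frac12-\frac{u^2}4)y=0$. Moreover $|y(0)|+|y'(0)|/\sqrt n\asymp(n/e)^{n/2}$. Therefore, on $|s|\le m$, the critical points counted with the sign $(-1)^{\ind}$ have density
$$a\cos(s-s_j)+O(\ell^C\alpha/n),\qquad\text{where }|a|\asymp\alpha.$$
The two endpoints of a bar have opposite signs. So the part of this signed measure which comes from the bars of length at most $\de$ has a primitive bounded by $\sum_k\langle b_k(\cC^s,\cC^{s-\de})\rangle$. This is $\lesssim\alpha\sqrt\de$ by Proposition \ref{upper}. Hence, for an interval $\mathcal I\subset[-m/4,m/4]$ and a function $\phi$ with $|\phi|+|\phi'|\le C$ on $\mathcal I$,
\begin{equation}\label{euler}
\Big|\sum_k(-1)^k\int_{\mathcal I}\phi\,d\Pi_k^\de-a\int_{\mathcal I}\phi(s)\cos(s-s_j)\,ds\Big|\lesssim\alpha\sqrt\de.
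\end{equation}

\emph{Step 2: a meromorphic function.} Define
$$\Gamma^\de(\zeta)=\frac{a\zeta}{1+\zeta^2}+\sum_{k\le j}(-1)^k\int_{s_j}^\infty e^{\zeta(s-s_j)}d\Pi_k^\de-\sum_{k>j}(-1)^k\int_{-\infty}^{s_j}e^{\zeta(s-s_j)}d\Pi_k^\de.$$
The two sums are entire. We study $\Gamma^\de$ on the circle $|\zeta-i|=1/4$, writing $\zeta=\la+i\xi$ and $\varpi(\zeta)=\frac12\re(1+\zeta^2)\ge-9/32$.

Suppose that $\la\ge\ell^{-2}$. Then $\zeta/(1+\zeta^2)=\int_{-\infty}^0e^{\zeta s}\cos s\,ds$. By Lemma \ref{negl}, the levels below $s_j-\ell^6$ and the indices with $s_k<s_j-\ell^6$ have negligible contributions. So (\ref{euler}) gives
\begin{equation}\label{half}
\Gamma^\de(\zeta)=\sum_{s_j-\ell^6\le s_k\le s_j}(-1)^k\int e^{\zeta(s-s_j)}d\Pi_k^\de+O(\ell^C\alpha\sqrt\de).
\end{equation}
Apply (\ref{fourier}) with $v=\log(1/\de)$ to each term. This yields
\begin{equation}\label{gamma}
|\Gamma^\de(\zeta)|\lesssim\alpha\,\de^{-\varpi(\zeta)}.
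\end{equation}
The same bound holds for $\la\le-\ell^{-2}$, by using the indices $k>j$. On the remaining arcs, of length $O(\ell^{-2})$, Lemma \ref{negl} and Corollary \ref{length} give (\ref{gamma}) with an extra factor $n^2$.

The function $(\zeta-i)\,\de^{(1+\zeta^2)/2}\,\Gamma^\de(\zeta)/\alpha$ is holomorphic on the disc, and its modulus at the centre is $\asymp1$. By Jensen's inequality, the mean of its log-modulus on the circle is at least $-C$. Together with (\ref{gamma}), this provides a point $\zeta=i+e^{i\vartheta}/4$, with $\pi/4\le\vartheta\le\pi/3$, where
$$|\Gamma^\de(\zeta)|\gtrsim\alpha\,\de^{-\varpi(\zeta)}.$$
At this point $\la\ge1/8$ and $\varpi(\zeta)\le-1/8$. None of the exponents so far depends on $C_1$ or $C_2$.

\emph{Step 3: isolating the degree $j$.} Subtract the formulas (\ref{half}) for $\de'$ and $\de$. Only the bars of length in $(\de',\de]$ remain. Those of degree $j$ appear through their births alone. Those of smaller degree appear, up to negligible terms, through both endpoints and with opposite signs. By Corollary \ref{length},
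$$\Gamma^{\de'}(\zeta)-\Gamma^\de(\zeta)=(-1)^j\widehat\Sigma(\zeta)+O\big(\ell^C\alpha\,\de^{(1-\la^2)/2}\big).$$
Now $\de^{(1-\la^2)/2}\le\de^{7/32}\de^{-\varpi(\zeta)}$, while (\ref{gamma}) gives $|\Gamma^{\de'}(\zeta)|\le\ell^{C-C_1/8}\alpha\,\de^{-\varpi(\zeta)}$. We fix $C_1$ large and take $C_2\ge C_1$. Then $|\widehat\Sigma(\zeta)|\gtrsim\alpha\,\de^{-\varpi(\zeta)}=\de^{\xi^2/2}N$.

Put $t=\log(1/\de)$ and apply (\ref{fourier}) to $\Sigma$ with $v=t-C_2\log\ell$. We get
$$\widehat\Sigma(\la)\ge\big(\ell^{-C-25C_2/32}-\ell^{C-C_2}\big)N.$$
For $C_2$ large, this proves the proposition for one value $\la_0\in[0,1/4]$.

\emph{Step 4: the other values of $\la$.} On the admissible interval, which is $[-1,1]$ or $[-A-1,A+1]$, set
$$\psi(\la)=\log\big(\ell^{C'}N(\de,\la)/\widehat\Sigma(\la)\big).$$
We choose $C'$ so large that $\psi\ge1$ and that $C'\ge C+4$, with $C$ as in (\ref{fourier}). Then $\psi''=t-\mathcal V$, where $\mathcal V$ is the variance of the probability measure $e_\la\Sigma/\widehat\Sigma(\la)$. If $v=t-\psi(\la)$ is nonnegative, (\ref{fourier}) with $\xi=1/\ell$ gives
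$$1-\mathcal V\xi^2/2\le e^{-v\xi^2/2}(1+\ell^{-4}),$$
whence $\mathcal V\ge v-1$. This last inequality is trivial if $v<0$. So $\psi''\le\psi+1\le2\psi$.

The function $y=\psi'/\psi$ thus satisfies $y'\le2-y^2$. Since it is finite on $[-1,1]$, we must have $y\le C$ for $\la\ge-1/2$ and $y\ge-C$ for $\la\le1/2$. Hence $\psi(\la)\le C\psi(\la_0)\le C\log\ell$ on the whole interval.
\end{proof}

\subsection{Proofs of Theorems \ref{main}, \ref{bars} and \ref{euclid}}

\begin{proof}[Proof of Theorem \ref{euclid}]
\emph{Upper bound.} Suppose that $s_j\le0$. We have $b_j(\cC^0)\le1+b_{j+1}(\cC,\cC^0)$, and relative Betti numbers are subadditive. Cut $[0,m/2]$ into intervals of length $1/m$. The points of index $j+1$ above the level $m/2$ are negligible by Lemma \ref{negl}. For $1\le\la\le A+1$, Proposition \ref{upper} then gives, up to a negligible term,
$$\langle b_j(\cC^0)\rangle\lesssim\alpha\,n^{(\la^2-1)/2}e^{-\la|s_j|}.$$
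If $s_j\ge0$, the same bound follows by cutting $[-m/2,0]$ and using $-\la$. Take $\la=\max(1,|s_j|/\ell)$ when $|s_j|\le A\ell+2$, and $\la=A$ for the other degrees.

\emph{Lower bound.} Let $C_3$ be a large constant, and set
$$t=\min(t_1,t_2),\qquad t_1=\big(\sqrt{|s_j|}+\sqrt{2C_3\log\ell}\,\big)^2,\qquad t_2=\log\frac n{m\ell^{C_1}}.$$
We have $\frac12(t+s_j^2/t)=|s_j|+(t-|s_j|)^2/2t$ and $t_2=\ell-O(\log\ell)$. Hence
\begin{equation}\label{opt}
\tfrac12(t+s_j^2/t)=I(s_j)+O(\log\ell).
\end{equation}
Put $\de=e^{-t}$, $\de'=\de\ell^{-C_1}$, $\Sigma=\Sigma_j^{\de',\de}$, $\la=-s_j/t$ and $h=\sqrt{\log\ell/t}$. The pairs $(\de,\la\pm h)$ are admissible. Indeed $|\la|+h\le1$ if $t=t_1$, and $\de\lesssim1/n$ if $t=t_2$. Proposition \ref{lower} and Corollary \ref{length} give
$$\int e^{\pm hs}e_\la\,d\Sigma=e^{\pm hs_j}\widehat\Sigma(\la\pm h)\lesssim\widehat\Sigma(\la).$$
So half of the mass of $e_\la\Sigma$ lies in $[-\varrho,\varrho]$, where $\varrho=C\sqrt{t\log\ell}$. Here and below $C$ does not depend on $C_3$.

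We apply Proposition \ref{smooth} twice, with $v=t-C_3\log\ell\ge t/2$. First let $\Phi$ be a smooth cutoff, equal to one on $[-\varrho,\varrho]$ and supported in $[-2\varrho,2\varrho]$. The error is at most $\ell^{C-C_3}N$, and $\Phi_v\le1/10$ outside $[-3\varrho,3\varrho]$. Hence $\Sigma'[-3\varrho,3\varrho]\ge\widehat\Sigma(\la)/4$ if $C_3$ is large.

Next let $\Phi\ge0$ be a fixed bump function, rescaled so as to have integral one and support in $(-\de',0)$. Then $\|\Phi^{(k)}_{v'}\|_\infty\le C(\de'^2+v')^{-(k+1)/2}$ for all $v'\ge0$ and $k\le2$. So the error is again at most $\ell^{C-C_3}N$. Moreover $\Phi_v\ge\ell^{-C}$ on $[-3\varrho,3\varrho]$. For $C_3$ large we get $\int\Phi\,e_\la\,d\Sigma\gtrsim N$, and so
$$\Sigma(-\de',0)\gtrsim\de Ne^{\la s_j}=\alpha\exp\big(-\tfrac12(t+s_j^2/t)\big).$$
A bar which is born in $(-\de',0)$ and is longer than $\de'$ contains the level $0$. Thus $\langle b_j(\cC^0)\rangle\ge\Sigma(-\de',0)$, and (\ref{opt}) finishes the proof.
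\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{bars}]
Recall from \cite{GW1} that $\Vol_{FS}(\R P^n)=\sqrt\pi/\Gamma(\frac{n+1}2)$. By Proposition \ref{reduction} and Stirling's formula, (\ref{def-a}) holds with
$$a_{j,n}=\frac{2\pi^{(n+1)/2}}{\Gamma(\frac{n+1}2)}\,\beta_j\asymp\frac{\beta_j}\omega.$$
Let $r_0\to\infty$ in Theorem \ref{euclid}. Since $\big||s_j|-x\big|\le\pi/2$ and $\bar a_{j,n}=n^{-1/2}e^{-I(x)}$, we obtain Theorem \ref{main}. Theorem \ref{bars} is the case $\la=0$ of Corollary \ref{length} and Proposition \ref{lower}.
\end{proof}

\section{Determinants of perturbed random symmetric matrices}\label{part2}

We write $R(z)=(G-z)^{-1}$ and $Y=\tr R$. The norms $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ are the operator, Hilbert--Schmidt and trace norms.

\subsection{Large random symmetric matrices}

\begin{Lemma}\label{tail}
The estimate (\ref{gauss}) holds.
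\end{Lemma}

\begin{proof}
Fix $t\in\R$. Let $N'$ be the number of eigenvalues in $(-\infty,t]$ of a GUE matrix of size $n$, with weight $e^{-x^2/2}$. Let $\phi_k$ be the Hermite functions and $B_{kl}=\int_{-\infty}^t\phi_k\phi_l$. Then $N'$ is a sum of independent Bernoulli variables, whose parameters $q_k$ are the eigenvalues of $(B_{kl})_{k,l<n}$ \cite[\S4.2]{AGZ}. As $(B_{kl})$ is a projection, the $q_k(1-q_k)$ are the squared singular values of the block $B=(B_{kl})_{k<n\le l}$.

The Hermite equation shows that the matrix $(k-l)B_{kl}=(\phi_k\phi_l'-\phi_k'\phi_l)(t)$ has rank at most two. By Beckermann and Townsend \cite{BT}, the $(2k+1)$-th singular value of such a matrix $B$ is at most $4\exp(-\pi^2k/\log16\gamma)\|B\|$. Here $\gamma$ is the cross-ratio of two disjoint intervals containing the row and column indices, and $\gamma\le n$ for every finite truncation of $B$. After reordering, $\min(q_k,1-q_k)\le Ce^{-ck/\ell}$. Summing over $k$, we get
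$$\log\E\,e^{\tau(N'-\E N')}\le C\ell(1+\tau^2)\qquad(\tau\in\R).$$

By Forrester and Rains \cite{FR}, $N'$ is distributed as $\lfloor(N_n+N_{n+1})/2\rfloor$, where $N_n$ and $N_{n+1}$ are the counts for independent GOE matrices of sizes $n$ and $n+1$. Jensen's inequality transfers the above bound to $N_n-\E N_n$. By interlacing $\E N_n=\E N'+O(1)$, and by G\"otze and Tikhomirov \cite{GT} $\E N'=\mu_n(-\infty,t]+O(1)$, uniformly in $t$. We conclude by a union bound over the $n+1$ quantiles of $\mu_n$ and by the Gaussian concentration of $\|G\|$.
\end{proof}

The next lemma is a mesoscopic form of Johansson's theorem \cite{Jo}, and we prove it by his method.

\begin{Lemma}\label{laplace}
Let $z_1,z_2,z_3$ satisfy $|z_k|\le\sqrt n$ and $\im z_k\ge\eta_0/4$, and let $\kappa_1,\kappa_2,\kappa_3$ be bounded complex numbers. Then $Z=\re\sum\kappa_k(\cL_G-U)(z_k)$ satisfies
$$\log\E\,e^Z=\frac12\sum_{k,l}\re(\kappa_k\bar\kappa_l)\log\frac{\sqrt n}{|z_k-\bar z_l|}+O(1).$$
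\end{Lemma}

\begin{proof}
Write $Z=\tr g(G)+\text{const}$. For $0\le\tau\le1$, let $\E_\tau$ be the expectation tilted by $e^{\tau Z}$. By (\ref{disc}) and (\ref{gauss}), $\E_\tau\La^2\le C\ell^4$. Gaussian integration by parts gives $\E_\tau(n+zY+Y^2+Y')=2\tau\,\E_\tau\tr(Rg'(G))$. With $\eta=\im z\ge\eta_0/4$, we deduce from (\ref{disc}) that
$$(2M+z)\,\E_\tau(Y-M)=-M'+2\tau\int\frac{g'(t)}{t-z}\,d\mu_n+O\Big(\frac{\ell^4}{\eta\eta_0}\Big).$$
Divide by $2M+z$ and integrate along the vertical ray above $z_k$, where $|2M+z|\asymp\sqrt n+\eta$. The first and last terms contribute $O(1)$.

For the middle term, set $\mathcal K(z,z')=-2\log(1-M(z)M(z')/n)$, with $M(\bar z)=\overline{M(z)}$. The quadratic equation for $M$ gives
$$\frac2{2M(z)+z}\int\frac{d\mu_n}{(t-z)(t-z')}=-\partial_z\mathcal K(z,z').$$
Hence $\E_\tau(\cL_G-U)(z_k)=\frac\tau2\sum_l\big(\kappa_l\mathcal K(z_k,z_l)+\bar\kappa_l\mathcal K(z_k,\bar z_l)\big)+O(1)$. Here $\mathcal K(z_k,z_l)=O(1)$ and $\mathcal K(z_k,\bar z_l)=2\log(\sqrt n/|z_k-\bar z_l|)+O(1)$. Finally $\log\E\,e^Z=\int_0^1\E_\tau Z\,d\tau$.
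\end{proof}

\subsection{Two inequalities for weighted determinants}

Put $\kappa=1-i\la$ and $V(B,z)=\exp\re(\kappa\cL_B(z))$. For invertible $B$, this tends to $|\det B|\,e^{-\la s_{\ind B}}$ as $z\to0$.

\begin{Lemma}\label{fresh}
For real $x$, the function $V(B,x+(i-\la)y)$ increases with $y>0$. Moreover, if $G'$ is a GOE matrix, then
$$\E\Big[|\det(B+\sqrt\ep G')|\,e^{-\la s_{\ind(B+\sqrt\ep G')}}\Big]\le e^{\la^2n\ep/2}\,\E\,V\big(B,\la\sqrt n\,\ep+(i-\la)y\big),$$
where $y$ is $\sqrt\ep/|\kappa|$ times the norm of a standard Gaussian vector of $\R^k$, and $k$ depends only on $A$.
\end{Lemma}

\begin{proof}
Let $z=x+(i-\la)y$, $R=(B-z)^{-1}$ and $\tr R=Y_1+iY_2$. Then $\tr|R|^2=Y_2/y$. Since $\kappa(i-\la)=i|\kappa|^2$,
$$\partial_xV=-(Y_1+\la Y_2)V,\qquad\partial_yV=|\kappa|^2Y_2V,\qquad\partial_y^2V=\big(|\kappa|^4Y_2^2+O(Y_2/y)\big)V.$$
This proves the first claim. The generator $\mathcal G$ of the matrix Brownian motion satisfies
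$$\frac{\mathcal GV}V=-\frac12\re\kappa\big((\tr R)^2+\tr R^2\big)+\tr(\re\kappa R)^2=\frac{Y_2^2-Y_1^2}2-\la Y_1Y_2+O\Big(\frac{Y_2}y\Big).$$
Let $\mathcal A=\frac1{2|\kappa|^2}\big(\partial_y^2+\frac{k-1}y\partial_y\big)+\la\sqrt n\,\partial_x$. For $k$ large enough,
$$\big(\mathcal A+\tfrac12\la^2n-\mathcal G\big)V\ge\tfrac12\big(Y_1+\la Y_2-\la\sqrt n\big)^2V\ge0.$$
Let $z_t$ be the diffusion generated by $\mathcal A$, independent of $G'$ and started at $x=0$, $y=y_0>0$. Its component $y$ is a rescaled Bessel process of dimension $k$. Then $e^{\la^2n(\ep-t)/2}\,\E\,V(B+\sqrt tG',z_{\ep-t})$ is nonincreasing in $t$. The differentiation is legitimate because $V$ grows polynomially and its first two derivatives are $O_n((1+y^{-2})V)$. Compare $t=\ep$ with $t=0$, and let $y_0\to0$.
\end{proof}

\begin{Lemma}\label{perturb}
Let $R=R(z)$ and $D=|R|^{1/2}$. Let $E_0,E_1,E_2$ be real symmetric matrices, and put $X_k=DE_kD$. If $\|X_0\|\le1/4$, then
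\begin{multline*}
\log\frac{V(G+E_0+E_1+E_2,z)}{V(G,z)}\le\re\kappa\Big(\tr RE_0-\frac12\tr(RE_0)^2\Big)\\
+C\Big(\|X_0\|\,\|X_0\|_2^2+|\tr RE_1|+\|X_0\|_2\|X_1\|_2+\|X_1\|_2^2+\|X_2\|_1\Big).
\end{multline*}
\end{Lemma}

\begin{proof}
The spectral part of $X_1$ outside $[-1/8,1/8]$ has trace norm at most $8\|X_1\|_2^2$. Moving it to $X_2$, we may assume that $\|X_1\|\le1/8$. In the same way, write $X_2=X_2'+X_2''$ with $\|X_2'\|\le1/8$ and $\operatorname{rank}X_2''\le8\|X_2\|_1$.

The perturbation $X=X_0+X_1+X_2'$ has norm at most $1/2$. It changes $\cL_G(z)$ by $\tr\log(1+\mathcal UX)$, where $\mathcal U=R|R|^{-1}$ is unitary. Expand this to first order around $X_0$, and expand $\tr\log(1+\mathcal UX_0)$ to second order around $0$. This gives the stated terms. Adding $X_2''$ multiplies the modulus of the determinant by at most $e^{2\|X_2''\|_1}$. By interlacing, it changes $\im\cL$ by at most $\pi\operatorname{rank}X_2''$.
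\end{proof}

\subsection{Proof of Proposition \ref{key}}\label{keyproof}

In Steps 1 to 4, the exponents in the factors $\ell^C$ do not depend on $C_0$.

\paragraph{Step 1: the Hessian.} We work at a fixed point, in an eigenbasis of $G$, with eigenvalues $g_a$. Integrals in $\eta$ are over $[\eta_0,\eta_1]$. The gradient of $\Psi$ is $P=\frac1{2n}\int\im R(i\eta)\,d\eta$. Its Hessian is the form $\sum_{c,d}w_{cd}B_{cd}B'_{cd}$, where
$$w_{cd}=-\frac1{2n}\int\im\frac1{(g_c-i\eta)(g_d-i\eta)}\,d\eta.$$
Put $\mathcal W(T,T')_{ab}=\sum_{c,d}w_{cd}T_{acd}T'_{bcd}$ and $\tilde T_{acd}=T_{acd}-\de_{ac}p_d-\de_{ad}p_c$. By (\ref{wick}), the equations $F_K=u$ and $\nabla F_K=0$ read
\begin{equation}\label{cond}
f=u-\Psi-\sqrt\ep f',\qquad p=-(1-2P)^{-1}\big(\sqrt\ep\,\nabla f'+T(P)\big).
\end{equation}
When they hold, $\nabla^2F_K=G+E-u+\sqrt\ep G'$, where
$$E=(\Psi-\tr PG)\,\mathrm{Id}-4PG+2fP+Q(P)+\mathcal W(\tilde T,\tilde T).$$
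Here $T(P)$ and $Q(P)$ denote contractions on two indices, and $G'$ is the GOE matrix of $f'$.

Integrating the Dirac masses in the variables $f$ and $p$ produces a factor at most $(2\pi)^{-n/2}\det(1-2P)^{-1}e^{-|p|^2/2}$. From now on, $f$ and $p$ are given by (\ref{cond}). They are affine functions of the standard Gaussian vector $\zeta$ formed by $f'$, $\nabla f'$ and the normalized coordinates of $T$ and $Q$. This vector is independent of $G$ and $G'$. By Lemma \ref{fresh}, the quantity to be estimated is at most
\begin{equation}\label{start}
(2\pi)^{-n/2}e^{\la s+\la^2m/2}\,\E\Big[\frac{\La\,e^{-|p|^2/2}}{\det(1-2P)}\,V(G+E,z)\Big],\qquad z=u+\la\eta_0+(i-\la)y,
\end{equation}
and we are free to increase $y$.

\paragraph{Step 2: the sizes of the terms.} Fix $G$ and put $\gamma=1+\min(\La,n)/m$. For $\eta\ge\eta_0$, (\ref{disc}) gives $\tr|R(i\eta)|\le C\gamma\ell\sqrt n$ and $\tr|R(i\eta)|^2\le C\gamma\sqrt n/\eta$. It also gives
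$$Y(i\eta)=i\sqrt n+O(\eta+\La/\eta),\qquad\theta'(\eta)=-\re Y(i\eta)=O(\La/\eta),\qquad\theta(\eta)=O(\La).$$
Since $|w_{cd}|\le\ell/(n|g_d-i\eta_0|)$ and $K\ge m$, we deduce
\begin{gather*}
\max|w_{cd}|\le\frac1{m\sqrt n},\quad\sum_d|w_{ad}|\le\frac{C\gamma\ell^2}{\sqrt n},\quad\sum_d(w_{ad}^2+w_{dd}^2)\le\frac{C\gamma\ell^2}{mn},\quad\sum_{c,d}w_{cd}^2\le\frac{C\gamma^2\ell^2}n,\\
0\le P\le\frac\ell n,\qquad\tr P\le\frac{C\gamma}m,\qquad\|PG\|+|\tr PG|+|\Psi|\le\frac{C\La}{m\sqrt n}.
\end{gather*}
In particular, the linear map $\zeta\mapsto p$ has norm at most $C\sqrt{\gamma\ep}$, and $\zeta\mapsto\tilde T$ has norm at most $C\sqrt{\gamma m}$.

The mean of $\mathcal W(T,T)$ is diagonal, with entries $\sum_{c,d}w_{cd}+\sum_cw_{cc}+2\sum_dw_{ad}+2w_{aa}$. Using the above formulas for $Y$ and $\tr R(i\eta)^2=O(1+\La/\eta^2)$, we find that these entries equal $\varsigma+\varphi(g_a)+O(\La^2/m\sqrt n)$, where
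$$\varsigma=\frac{\theta(\eta_1)-\theta(\eta_0)}{\sqrt n},\qquad\varphi(t)=-\frac1{\sqrt n}\int\frac{t\,d\eta}{t^2+\eta^2}=O\Big(\frac1{\sqrt n}\Big).$$
The entries of $Q(P)$ have variance at most $C\tr P^2$. Those of $\mathcal W(\tilde T,\tilde T)-\mathcal W(T,T)$ are combinations of $\sum_dw_{bd}T_{abd}p_d$, its transpose, $\de_{ab}\sum_dw_{ad}p_d^2$ and $w_{ab}p_ap_b$. So their $L^2$-norms are at most $C\gamma\ell^2\sqrt{\gamma\ep/n}$.

Altogether, let $\mathcal W^\circ$ be the centred version of $\mathcal W(T,T)$. Then
$$E=E_0+E',\qquad E_0=\varsigma+\varphi(G)+\mathcal W^\circ.$$
Here $E'$ is the sum of a deterministic diagonal matrix of norm $O(\La^2/m\sqrt n)$ and of a matrix whose entries have $L^2$-norm at most $\ell^C\La/\sqrt{mn}$.

\paragraph{Step 3: typical values.} Fix $z$ such that
\begin{equation}\label{mu}
\mu:=\sqrt n\im z\ge\max\big(m/4,\ \La^2/\sqrt m\big).
\end{equation}
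Then $\La/\mu\le2m^{-1/4}$ and $\gamma^2/\mu\le C/m$. With $R=R(z)$ and $D=|R|^{1/2}$, we have
$$\|D\|^2\le\sqrt n/\mu,\qquad\|D\|_2^2\le C\ell\sqrt n,\qquad\|R\|_2^2\le Cn/\mu,\qquad|Y(z)|\le C\sqrt n.$$
View a $3$-tensor as an $n^2\times n$ matrix and $w$ as a diagonal matrix of size $n^2$, so that $\mathcal W(T,T')=T^twT'$. Set
$$\chi(z)=\varsigma Y(z)+\tr R(z)\varphi(G)-Y(z)^2\sum_{c,d}w_{cd}^2.$$
We claim that on a set $\mathcal S$ of vectors $\zeta$ of probability at least $1/2$:
\begin{itemize}
\item[(a)] $\|DE_0D\|\le\ell^Cm^{-1/4}$ and $\|DE_0D\|_2\le\ell^C(1+\La/\sqrt m)$;
\item[(b)] $\|DE'D\|_2+|\nabla_\zeta\tr RE|\le\ell^C\La/\sqrt m$ and $|\tr RE'|\le\ell^C\La^2/\sqrt m$;
\item[(c)] $\sqrt{\gamma m}\,\|D\|\,\|w\tilde TD\|\le\ell^C/\sqrt m$;
\item[(d)] $|\tr RE_0-\frac12\tr(RE_0)^2-\chi(z)|\le\ell^C\La^2/\sqrt m$;
\item[(e)] $|p|^2\ge m-1$.
\end{itemize}
By Markov's inequality, it suffices to prove (a)--(d) in mean.

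The Hilbert--Schmidt and trace bounds in (a) and (b) follow by summing over entries. For the gradient, note that $\tr RE$ is a quadratic polynomial in $\zeta$, so the mean square of its gradient is at most twice its variance. The variance of $\tr R\mathcal W^\circ$ is at most $C\|R\|_2^2\sum w_{cd}^2\le\ell^C/m$, and that of $\tr RE'$ is at most $\ell^C\La^2/m$.

For the operator norms we use Chevet's inequality \cite{LT}: if $Z$ has independent standard Gaussian entries, then $\E\|BZB'\|\le\|B\|\|B'\|_2+\|B\|_2\|B'\|$. The tensor $T$ is $6^{-1/2}$ times a sum of six such matrices. Therefore
\begin{equation}\label{lip}
\|D\|\,\E\|wTD\|\le C\|D\|\big(\|w\|_2\|D\|+\|w\|\|D\|_2\big)\le\ell^C\Big(\frac\gamma\mu+\frac1{m\sqrt\mu}\Big).
\end{equation}
Moreover $\|D\|^2\,\E\|w(\tilde T-T)D\|_2^2\le\ell^C\gamma^2/(n\mu)$ and $\gamma m\le2n$. This gives (c). If $T'$ is an independent copy of $T$, then Jensen's inequality and a rotation of the pair $(T,T')$ give $\E\|D\mathcal W^\circ D\|\le2\,\E\|DT^twT'D\|$. Applying Chevet's inequality twice, we bound this by
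$$C\big(\|D\|\|D\|_2\|w\|_2+\|D\|_2^2\|w\|\big)\le\ell^C/\sqrt m.$$
Since $\|D(\varsigma+\varphi(G))D\|\le C\La/\mu$, (a) follows.

For (d), we have $\|D(\varsigma+\varphi(G))D\|_2\le C\La/\sqrt m$, so it remains to treat $\tr(R\mathcal W^\circ)^2$. For $a\ne b$, the terms of $\mathcal W(T,T)_{ab}$ with $a,b,c,d$ distinct are, for $c<d$, independent products of two independent standard Gaussians. The other terms have total variance $O(\gamma\ell^2/mn)$. Hence
$$\E(\mathcal W^\circ_{ab})^2=2\sum_{c,d}w_{cd}^2+O\Big(\frac{\ell^C\gamma^{3/2}}{n\sqrt m}\Big),$$
while $\E(\mathcal W^\circ_{aa})^2\le C\sum w_{cd}^2$. Multiplying by $R_{aa}R_{bb}$ and summing gives
$$\E\tr(R\mathcal W^\circ)^2=2Y^2\sum_{c,d}w_{cd}^2+O(\ell^C\La^2/\sqrt m).$$
The gradient of $\tr(R\mathcal W^\circ)^2$ is at most $C\|D\mathcal W^\circ D\|_2\|D\|\|wTD\|$. By the Poincar\'e inequality, (\ref{lip}) and the equivalence of Gaussian moments, its standard deviation is at most $\ell^C\gamma/m$. This proves (d).

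Finally $|p|\ge|\sqrt\ep\,\nabla f'+T(P)|$. The square of the right-hand side stochastically dominates $\ep|\nabla f'|^2$, which has mean $m$ and variance $2m^2/n$. This proves (e).

\paragraph{Step 4: the mean over $\zeta$.} Write $\zeta=\zeta_0+\Delta$, where $\zeta_0$ is a nearest point of $\mathcal S$. Then $E(\zeta)=E(\zeta_0)+E_{\rm lin}+E_2$, with $E_{\rm lin}$ linear and $E_2$ quadratic in $\Delta$. By (b), (c) and Step 2,
$$\|DE_{\rm lin}D\|_2\le\frac{\ell^C|\Delta|}{\sqrt m},\qquad|\tr RE_{\rm lin}|\le\frac{\ell^C\La|\Delta|}{\sqrt m},\qquad\|DE_2D\|_1\le C\|D\|^2\|w\|\gamma m|\Delta|^2\le\frac{C|\Delta|^2}m.$$
By (e), $|p|^2\ge m-1-C\sqrt{m\gamma\ep}\,|\Delta|$. Apply Lemma \ref{perturb} with $E_0(\zeta_0)$ and $E_1=E'(\zeta_0)+E_{\rm lin}$. All the error terms are at most $\ell^Cm^{-1/4}(\La^2+|\Delta|^2)$, and so is $-\log\det(1-2P)$.

We now fix $C_0$ so large that $\ell^Cm^{-1/4}\le\ell^{-6}$. The Gaussian isoperimetric inequality gives $\Pro(|\Delta|>t)\le e^{-t^2/2}$. Hence, under (\ref{mu}),
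\begin{equation}\label{mean}
\E_\zeta\Big[\frac{e^{-|p|^2/2}}{\det(1-2P)}\,V(G+E,z)\Big]\le C\,V(G,z)\exp\Big(-\frac m2+\re\kappa\chi(z)+\frac{C\La^2}{\ell^6}\Big).
\end{equation}

\paragraph{Step 5: the mean over $G$ and $y$.} We always have $\chi(z)=O(\La+\gamma^2\ell^2)$. Suppose now that $\La\le\ell^3$ and $\eta_0/4\le y\le4\eta_0$, so that $|z|\le C\eta_0$. Let $z_1,z_2$ be among $z$ and the points $i\eta$. By (\ref{disc}), up to errors $O(1+\La/(\im z_1\im z_2))$, the trace of $R(z_1)R(z_2)$ vanishes and that of $R(z_1)R(\bar z_2)$ equals $2i\sqrt n/(z_1-\bar z_2)$. Therefore
\begin{align*}
\tr R(z)\varphi(G)&=-\int\frac{i\,d\eta}{z+i\eta}+O(1)=-\log\frac{\eta_1}{\eta_0}+O(1),\\
n\sum_{c,d}w_{cd}^2&=\frac12\iint\frac{d\eta\,d\eta'}{(\eta+\eta')^2}+O(1)=\frac12\log\frac{\eta_1}{\eta_0}+O(1).
\end{align*}
As $Y(z)=i\sqrt n(1+O(\ell^3/m))$, we obtain
$$\re\kappa\chi(z)=\la\big(\theta(\eta_1)-\theta(\eta_0)\big)-\frac12\log\frac{\eta_1}{\eta_0}+O(1).$$
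Apply Lemma \ref{laplace} at the points $z,i\eta_0,i\eta_1$, with the coefficients $\kappa,i\la,-i\la$. Since $\im U(i\eta)=0$, this gives
\begin{equation}\label{final}
\E\Big[1_{\La\le\ell^3}\,e^{\re\kappa(\cL_G-U+\chi)(z)}\Big]\le C\Big(\frac{\eta_0}{\eta_1}\Big)^{1/2}\Big(\frac{\sqrt n}{\eta_0}\Big)^{1/2}\Big(\frac{\sqrt n}{\eta_1}\Big)^{\la^2/2}=CK^{(1+\la^2)/2}.
\end{equation}

We return to (\ref{start}). Replace $y$ by $\bar y=\max(y,\eta_0/4)$. If (\ref{mu}) fails, which requires $\La>\ell^3$, increase it further until (\ref{mu}) holds. Since $|U'|\le\sqrt n$, this second increase changes $U(z)$ by $O(\La^2/\sqrt m)$. At the point $z$ given by $\bar y$, (\ref{U}) yields
$$\re\kappa U(z)=U(0)+|\kappa|^2\sqrt n\,\bar y-\la^2m-\la s+O(1+\bar y^2).$$
By (\ref{mean}), the quantity (\ref{start}) is thus at most
$$C\omega\,\E\Big[\exp\Big(|\kappa|^2\big(\sqrt n\,\bar y-\tfrac m2\big)+C\bar y^2\Big)\,\Upsilon(\bar y)\Big],$$
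where $\Upsilon(\bar y)$ is the mean over $G$ of $\La\exp\big(\re\kappa(\cL_G-U+\chi)(z)+C\La^2/\ell^6\big)$.

By (\ref{disc}) and (\ref{gauss}), the matrices with $\La>\ell^3$ contribute at most $1$ to $\Upsilon$, and $\Upsilon\le e^{C\ell^4}$ in all cases. By (\ref{final}), $\Upsilon(\bar y)\lesssim K^{(1+\la^2)/2}$ when $\bar y\le4\eta_0$.

Finally, put $a=|\kappa|\sqrt m$. Then $|\kappa|^2\sqrt n\,y=a|\xi|$, where $\xi$ is a standard Gaussian vector of $\R^k$, and $\E\,e^{a|\xi|-a^2/2}\le Ca^k\lesssim1$. The range $y<\eta_0/4$ carries the factor $e^{-a^2/4}$. The range $y>4\eta_0$, that is $|\xi|>4a$, carries a factor $O(e^{-m})$, which outweighs $e^{C\ell^4}$. Hence (\ref{start}) is $\lesssim\omega K^{(1+\la^2)/2}$. \qed

\end{document}
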